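\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ntt}[thm]{Notation}
\newtheorem{exam}[thm]{Example}

\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Surfaces in very general Fano complete intersections]{A sharp Chern number inequality for surfaces and families of rational curves on very general Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano hypersurfaces, rational surfaces, families of rational curves, Chern characters, Frobenius morphism.}
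\subjclass[2020]{Primary 14J70, Secondary 14J45, 14M20, 14C17.}

\begin{abstract}
We prove a sharp inequality between the degree, the canonical degree and the signature of any surface, not of general type, that maps to a very general complete intersection.
It follows that a very general hypersurface of degree $d$ in $\PP^n$ with $6n<d^2+3d-10$ contains no surface of non-positive canonical degree, and that its rational surfaces, if there are any, have large sectional genus.
This range is optimal up to four values of $n$.
We also bound from below the genus of one-parameter families of rational curves on such hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset \PP^n$ be a very general complex complete intersection of multidegree $(d_1,\ldots,d_c)$, with all $d_i\ge 2$ and $\dim X\ge 2$.
The main case is that of a hypersurface of degree $d\le n$.
Such a hypersurface is a Fano manifold, so it is covered by rational curves.
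If $d^2\le n+1$ and $n\ge d+2$, it is also covered by rational surfaces (see \cite{JS}).
When $d$ is large compared with $\sqrt n$, one would like to know whether any rational surface survives.
A negative answer would show that $X$ is not unirational (see \cite{Ko} and \cite{St}).

For curves, H.\ Clemens (\cite{Cl}) proved that a curve $C$ of geometric genus $g$ on a very general hypersurface satisfies $2g-2\ge (d+1-2n)\deg C$.
L.\ Ein (\cite{Ei}) and C.\ Voisin (\cite{Vo}) extended this to subvarieties of higher dimension, again for $d>n$.
In the Fano range, the closest earlier results are the following:
\begin{enumerate}
\item A smooth hypersurface of degree $d=n\ge 5$ is not swept out by del Pezzo surfaces (R.\ Beheshti and J.\ Starr \cite{BS}).
\item For $n$ up to about $d^2/6$, the variety of lines on $X$ contains no rational curve (E.\ Riedl and D.\ Yang \cite{RY}).
\item If $n$ is large and the ratio $d/n$ is close enough to $1$, then $X$ receives no generically finite morphism from a Hirzebruch surface, nor from a rational surface whose canonical degree is at most a given multiple of its degree (R.\ Beheshti and E.\ Riedl \cite{BR}).
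\end{enumerate}
Thus, beyond families of lines, these obstructions need $d$ to grow linearly with $n$, whereas planes disappear from $X$ already at $d\approx\sqrt{6n}$.
We close this gap.

By a \textit{surface over $X$} we mean a smooth connected projective surface $S$ with a morphism $f:S\to X$ that is generically finite onto its image.
We write $A$ for the class of $f^*\OO(1)$, $\sigma(S)=\frac13(K_S^2-2c_2(S))$ for the signature, and $g$ for the sectional genus, so that $2g-2=(K_S+A)\cdot A$.
We set
$$\delta:=\frac13\sum_{i=1}^c (d_i+1)(d_i+2)-2n .$$

\begin{thm}\label{Main}
Every surface $S$ over $X$ that is not of general type satisfies
$$K_S\cdot A-\sigma(S)\ \ge\ \delta\, A^2 .$$
\end{thm}

Here $f$ may be ramified, its image may be arbitrarily singular, and the image need not pass through a general point of $X$.
Equality is attained (Example \ref{Sharp}).
The inequality has the following consequences:

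\begin{thm}\label{Appl}
Let $S$ be a surface over $X$.
\begin{enumerate}
\item If $\delta>4$, then $K_S\cdot A>0$.
In particular, $-K_S$ is not pseudo-effective, so $S$ is not a del Pezzo, anticanonical rational, K3, Enriques or abelian surface.
\item If $\delta\ge 0$ and $S$ is rational, then $6g+2\ge(\delta+2)A^2$.
\item If $S$ is a $\PP^1$-bundle over a curve of genus $\gamma$, with fibers of $A$-degree $e$, then
$$e(2\gamma-2)\ge\Bigl(\delta+\frac1e\Bigr)A^2 .$$
In particular, $\delta\ge 0$ forces $\gamma\ge2$, for every $e$.
\item Let $B$ be an irreducible projective curve of geometric genus $\gamma$ in the Chow variety of $X$, whose general member is an integral rational curve of degree $e$.
If $6e<\delta+7$, then
$$2\gamma-2\ge\frac{\delta+7-6e}{3e}\deg B .$$
\end{enumerate}
\end{thm}

If $\delta\le-4$ and $X$ is not a quadric, then $X$ contains a plane (\cite{DM}), and every smooth projective surface occurs as a surface over $X$.
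Hence, for each such multidegree, (1) decides the existence of surfaces with $K_S\cdot A\le 0$ for all but four values of $n$, and (3) decides the existence of Hirzebruch surfaces over $X$ for all but at most two.
For hypersurfaces, $\delta>4$ reads $6n<d^2+3d-10$, and $\delta\le -4$ reads $6n\ge d^2+3d+14$.

We do not exclude all rational surfaces, and so we do not prove that $X$ fails to be unirational.
What remains are rational surfaces whose sectional genus is at least about $\delta/6$ times their degree, and on which every pencil of rational curves has degree at least about $\delta/6$.

In Section 2, we record how the generality of $X$ produces sections of the normal sheaf of $S$; this step goes back to \cite{Cl} and \cite{Ei}.
In Section 3, we describe some vector bundles on the plane in positive characteristic.
In Section 4, we tensor them with Frobenius pull-backs of the normal sheaf and count sections by means of Chern characters.
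In Section 5, we deduce Theorems \ref{Main} and \ref{Appl}.
The use of the Frobenius morphism to make up for the possible absence of Ulrich bundles is the idea behind the lim Ulrich sequences of L.\ Ma (\cite{Ma}) and of S.\ B.\ Iyengar, L.\ Ma and M.\ E.\ Walker (\cite{IMW}).

\section{Surfaces over very general complete intersections}

In this section the ground field is $\mathbb C$.

\begin{ntt}
Let $P:=\bigoplus_{i=1}^c H^0(\PP^n,\OO(d_i))$, and let $G=(G_1,\ldots,G_c)\in P$ be the equations of $X$.
For a surface $(S,f)$ over $X$, the differential of $f$ is injective as a map of sheaves.
We define the coherent sheaf $N$ by
$$0\longrightarrow T_S\longrightarrow f^*T_{\PP^n}\longrightarrow N\longrightarrow 0 .$$
The map $dG:T_{\PP^n}|_X\to\bigoplus_i\OO_X(d_i)$ vanishes on $T_X$, so it induces
$$\theta:N\longrightarrow\bigoplus_{i=1}^c\OO_S(d_iA).$$
\end{ntt}

\begin{lem}[cf.\ \cite{Cl} and \cite{Ei}]\label{General}
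If $G$ is very general, then for every surface $(S,f)$ over $X$ and every $H\in P$ there is $\nu\in H^0(S,N)$ with $\theta(\nu)=f^*H$.
\end{lem}

\begin{proof}
Every smooth projective surface embeds in $\PP^5$, so $(S,f)$ is given by a point of the open subscheme $\mathcal H\subset \mathrm{Hilb}(\PP^5\times\PP^n)$ of smooth connected surfaces.
Consider the closed subset of $\mathcal H\times P$ of pairs such that the equations vanish on the surface.
It is a countable union of smooth irreducible locally closed subvarieties $T_j$.
By generic smoothness, there is a dense open subset $P_j\subset P$ over which $T_j\to P$ is smooth, with possibly empty fibers.
We take $G\in\bigcap_jP_j$.

Let $t\in T_j$ correspond to $(S,f,G)$.
Let $\mathcal S\to T_j$ be the universal surface and $\varphi:\mathcal S\to\PP^n$ the universal map.
By smoothness, some tangent vector $v$ of $T_j$ at $t$ maps to $-H$.
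It defines a section of the normal bundle $T_{\mathcal S}|_S/T_S$, which $d\varphi$ sends to a section $\nu$ of $N$.
The equations attached to a point of $T_j$ vanish on the corresponding fiber of $\mathcal S$.
Differentiating this identity along a local lift of $v$, we get $\theta(\nu)-f^*H=0$.
\end{proof}

The hypothesis on the Kodaira dimension enters Theorem \ref{Main} only through the next lemma.

\begin{lem}\label{Curve}
Let $S$ be a surface over $X$ that is not of general type.
Then there is a smooth irreducible curve $C\subset S$ such that $C^2\ge0$ and $T_S(A)|_C$ is ample.
\end{lem}

\begin{proof}
Let $S\to S_0$ be a birational morphism to a minimal surface.
We choose a covering family of curves on $S_0$ whose general member $C$ is smooth, avoids any given finite set, and has $T_{S_0}|_C$ nef.

If $\kappa(S)=-\infty$, we take the lines of $\PP^2$ or the fibers of a ruling.
If $\kappa(S)=1$, we take the fibers of the elliptic fibration; then $T_{S_0}|_C$ is an extension of $\OO_C$ by $\OO_C$.
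If $\kappa(S)=0$, we take a high multiple of an ample linear system.
In this case $\Omega_{S_0}|_C$ is nef, by Y.\ Miyaoka's generic semipositivity theorem for non-uniruled varieties (\cite{Mi}).
Since $T_{S_0}\cong\Omega_{S_0}(-K_{S_0})$ and $K_{S_0}\cdot C=0$, the bundle $T_{S_0}|_C$ is nef as well.

A general member $C$ lies in the locus over which $S\to S_0$ is an isomorphism, and we regard it as a curve on $S$.
As it moves in a covering family, $C^2\ge0$ and $A\cdot C>0$.
Therefore $T_S(A)|_C$ is ample.
\end{proof}

\begin{exam}\label{Sharp}
Equality holds in Theorem \ref{Main} in the following cases:
\begin{enumerate}
\item $\delta=-4$ and $S$ is a plane in $X$. Here $(A^2,K_S\cdot A,\sigma(S))=(1,-3,1)$.
\item $S=X\subset\PP^3$ has degree $2$, $3$ or $4$. Here $(A^2,K_S\cdot A,\sigma(S))$ is $(2,-4,0)$, $(3,-3,-5)$ or $(4,0,-16)$, and $\delta$ is $-2$, $\frac23$ or $4$, respectively.
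\end{enumerate}
\end{exam}

\section{Vector bundles on the plane and binomial coefficients}

In this section and the next, $k$ is an algebraically closed field of characteristic $p>0$, and $q\ge p$ is a power of $p$.
The facts below are known: the bundle $U_q$ is an Ulrich bundle for $(\PP^2,\OO(q))$ (see \cite{ES}), and its sections form the Steinberg module of $\mathrm{SL}_3$ (see \cite[II.3]{Ja}).
We include the short proof.

\begin{dfn}
Let $x_0,x_1,x_2$ be the coordinates of $\PP^2$, let $h$ be the class of a line, and let $Q:=T_{\PP^2}(-1)$.
We define a vector bundle of rank $q$ by
$$U_q:=(\Sym^{q-1}Q)(q-1).$$
We denote by $R_{d,q}$ the space of forms of degree $d$ in $x_0^q,x_1^q,x_2^q$. It has dimension $\binom{d+2}{2}$.
\end{dfn}

\begin{lem}\label{Plane}
The bundle $U_q$ has the following properties:
\begin{enumerate}
\item It is a quotient of a direct sum of copies of $\OO(q-1)$.
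\item $\ch(U_q)=q+\frac32q(q-1)h+\frac14q(q-1)(4q-5)h^2$.
\item $h^0(U_q(j))=\frac12q(q+j)(2q+j)$ for $j\ge-q$.
\item For all $a,d\ge0$, the multiplication map
$$R_{d,q}\otimes H^0(U_q(-a))\longrightarrow H^0(U_q(qd-a))$$
is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Taking symmetric powers in the Euler sequence, we obtain
$$0\longrightarrow\OO(q-2)^{\oplus\binom q2}\longrightarrow\OO(q-1)^{\oplus\binom{q+1}2}\longrightarrow U_q\longrightarrow0 .$$
This gives (1), (2) and (3). It also shows that $U_q(-q)$ has no cohomology.

Consider a free module $W$ with basis $u,v$.
Over $\mathbb Q$, there is a $\mathrm{GL}(W)$-equivariant pairing on $\Sym^{q-1}W$ with values in $(\det W)^{\otimes(q-1)}$, determined by $\langle w^{q-1},w'^{\,q-1}\rangle=(w\wedge w')^{q-1}$.
In the monomial basis, its only non-zero entries are
$$\langle u^iv^{q-1-i},u^{q-1-i}v^i\rangle=\pm\binom{q-1}{i}^{-1}(u\wedge v)^{q-1}.$$
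Since $\binom{q-1}{i}\equiv(-1)^i \pmod p$, the pairing is defined, equivariant and perfect over $\mathbb Z_{(p)}$, and hence over $k$.
Applying it to $Q$, whose determinant is $\OO(1)$, we find $U_q^\vee\cong U_q(3-3q)$.
Thus $U_q(-2q)$ is Serre dual to $U_q(-q)$, and it has no cohomology either.

Let $\Phi:\PP^2\to\PP^2$ be the finite flat morphism $(x_0^q:x_1^q:x_2^q)$, and put $E:=\Phi_*U_q$.
We have shown that $E(-1)$ and $E(-2)$ have no cohomology.
Hence $E$ is $0$-regular and $\chi(E(t))=\mathrm{rk}(E)\binom{t+2}{2}$.
So $E$ is globally generated with $h^0(E)=\mathrm{rk}(E)$, that is, $E$ is trivial.
Therefore $H^0(\OO(d))\otimes H^0(E)\to H^0(E(d))$ is bijective, which is (4) for $a=0$.
The general case follows, because multiplication by $x_0^a$ embeds $U_q(-a)$ in $U_q$.
\end{proof}

\section{Frobenius pull-backs of the normal sheaf}

We now prove a counterpart of Theorem \ref{Main} over $k$, in which the conclusions of Lemmas \ref{General} and \ref{Curve} are taken as hypotheses.

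\begin{ntt}\label{Setup}
Let $S$ be a smooth connected projective surface over $k$, let $f:S\to\PP^n$ be a morphism, and let $A$ be the class of $f^*\OO(1)$.
We assume the following:
\begin{enumerate}
\item[(a)] The map of sheaves $T_S\to f^*T_{\PP^n}$ is injective. We call its cokernel $N$.
\item[(b)] The coordinates $x_0,x_1,x_2$ have no common zero on $S$, so they define a morphism $\pi:S\to\PP^2$.
\item[(c)] There is a map $\theta:N\to\bigoplus_{i=1}^c\OO_S(d_iA)$ whose image on global sections contains $\bigoplus_i\pi^*H^0(\PP^2,\OO(d_i))$.
\item[(d)] There is a smooth irreducible curve $C\subset S$ such that $C^2\ge0$ and $T_S(A)|_C$ is ample.
\end{enumerate}
By (a), the number $m:=A^2$ is positive, and $\pi$ is generically finite of degree $m$.
We put $V:=\pi^*U_q$, and we denote by $F:S\to S$ the absolute Frobenius morphism that raises functions to the $q$-th power.
It is flat because $S$ is smooth.
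The symbol $O(\cdot)$ refers to $q\to\infty$ with all the other data fixed, and $\sigma(S)$ still stands for $\frac13(K_S^2-2c_2(S))$.
\end{ntt}

The sheaf $\pi_*\OO_S$ is torsion-free of rank $m$.
So we can fix an integer $a\ge0$, independent of $q$, and injections
\begin{equation}\label{Sandwich}
\OO_{\PP^2}(-a)^{\oplus m}\hookrightarrow\pi_*\OO_S\hookrightarrow\OO_{\PP^2}(a)^{\oplus m}.
\end{equation}
We will estimate $h^0(F^*N\otimes V)$ from both sides.

\begin{lem}\label{Lower}
$h^0(F^*N\otimes V)\ge mq^3\sum_{i=1}^c\binom{d_i+2}{2}+O(q^2)$.
\end{lem}

\begin{proof}
If $\theta(\nu)=(H_1,\ldots,H_c)$, then $(F^*\theta)(F^*\nu)=(H_1^q,\ldots,H_c^q)$.
Hence, by (c), the image of
$$H^0(F^*N\otimes V)\longrightarrow\bigoplus_{i=1}^cH^0(V(qd_iA))$$
contains $\bigoplus_iR_{d_i,q}\cdot H^0(V)$.

By the projection formula and \eqref{Sandwich}, we have injections
$$H^0(U_q(j-a))^{\oplus m}\hookrightarrow H^0(U_q(j)\otimes\pi_*\OO_S)=H^0(V(jA))$$
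for all $j$, and they commute with multiplication by forms in $x_0,x_1,x_2$.
Thus Lemma \ref{Plane}(3) and (4) give
$$\dim\bigl(R_{d_i,q}\cdot H^0(V)\bigr)\ge m\binom{d_i+2}2h^0(U_q(-a))=mq^3\binom{d_i+2}2+O(q^2).$$
Summing over $i$ proves the lemma.
\end{proof}

\begin{lem}\label{Vanish}
For large $q$, we have $H^2(V)=0$ and $H^2(F^*T_S\otimes V)=0$.
\end{lem}

\begin{proof}
By Serre duality and Lemma \ref{Plane}(1), it is enough to show
$$H^0(\OO_S(K_S-(q-1)A))=0\quad\text{and}\quad\Hom\bigl(F^*(T_S(A)),\OO_S(K_S+A)\bigr)=0 .$$
The first equality holds once $(q-1)m>K_S\cdot A$, because $A$ is nef.

Suppose that the second group has a non-zero element, and put $E:=T_S(A)|_C$.
We divide this element by the highest possible power of the equation of $C$ and restrict to $C$.
The result is a non-zero map
$$F^*E\longrightarrow\OO_C(K_S+A-jC)$$
for some $j\ge0$.
As $C^2\ge0$, its image is a quotient line bundle of $F^*E$ of degree at most $(K_S+A)\cdot C$.

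On the other hand, $E$ is ample.
So there is $\varepsilon>0$ such that the tautological class of $\PP(E)$ remains nef after subtracting $\varepsilon$ times a fiber.
Since $F$ has degree $q$ on $C$, every quotient line bundle of $F^*E$ has degree at least $\varepsilon q$.
This is a contradiction for large $q$.
\end{proof}

\begin{lem}\label{Upper}
$h^0(F^*N\otimes V)\le q^3\bigl\{3nm+\frac32(K_S\cdot A-\sigma(S))\bigr\}+O(q^2)$.
\end{lem}

\begin{proof}
As $F$ is flat, (a) and the Euler sequence give exact sequences
\begin{gather*}
0\to F^*T_S\otimes V\to F^*f^*T_{\PP^n}\otimes V\to F^*N\otimes V\to0,\\
0\to V\to V(qA)^{\oplus(n+1)}\to F^*f^*T_{\PP^n}\otimes V\to0 .
\end{gather*}
For any exact sequence $0\to M'\to M\to M''\to0$ on $S$ with $H^2(M')=0$, we have
$$h^0(M'')\le h^0(M)-h^0(M')+h^1(M')=h^0(M)-\chi(M').$$
Hence, for large $q$, Lemma \ref{Vanish} implies
\begin{equation}\label{Three}
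h^0(F^*N\otimes V)\le(n+1)h^0(V(qA))-\chi(V)-\chi(F^*T_S\otimes V).
\end{equation}

By \eqref{Sandwich} and Lemma \ref{Plane}(3),
$$h^0(V(qA))\le m\,h^0(U_q(q+a))=3mq^3+O(q^2).$$
The Frobenius pull-back multiplies $\ch_j$ by $q^j$, and $\ch_2(T_S)$ has degree $\frac32\sigma(S)$.
Together with Lemma \ref{Plane}(2), this gives
\begin{align*}
\ch(F^*T_S)&=2-qK_S+\tfrac32q^2\sigma(S),\\
\ch(V)&=q+\bigl(\tfrac32q^2+O(q)\bigr)A+\bigl(q^3+O(q^2)\bigr)A^2 .
\end{align*}
In the Riemann--Roch formula, the terms of positive degree of the Todd class contribute only $O(q^2)$.
Therefore
\begin{align*}
\chi(V)&=mq^3+O(q^2),\\
\chi(F^*T_S\otimes V)&=q^3\bigl\{2m-\tfrac32K_S\cdot A+\tfrac32\sigma(S)\bigr\}+O(q^2).
\end{align*}
Substituting the three estimates into \eqref{Three} completes the proof.
\end{proof}

\begin{prop}\label{CharP}
In the situation of Notation \ref{Setup}, we have $K_S\cdot A-\sigma(S)\ge\delta A^2$.
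\end{prop}

\begin{proof}
We compare Lemmas \ref{Lower} and \ref{Upper}, divide by $q^3$, and let $q\to\infty$.
This yields
$$m\sum_{i=1}^c\binom{d_i+2}2\le3nm+\frac32\bigl(K_S\cdot A-\sigma(S)\bigr),$$
which is the assertion.
\end{proof}

\section{Proofs of the theorems}

We return to the complex numbers.

\begin{proof}[Proof of Theorem \ref{Main}]
We choose coordinates on $\PP^n$ such that $x_0,x_1,x_2$ have no common zero on $f(S)$.
Then conditions (a)--(d) of Notation \ref{Setup} hold over $\mathbb C$, by Lemmas \ref{General} and \ref{Curve}.
Condition (c) is witnessed by finitely many sections of $N$, one for each index $i$ and each monomial of degree $d_i$ in $x_0,x_1,x_2$.

The surface $S$, the curve $C$, the maps $f$ and $\theta$, and these sections are defined over a finitely generated subring $R\subset\mathbb C$.
After inverting an element of $R$, we may assume that $S$ and $C$ are smooth and projective over $R$ with geometrically connected fibers.
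We may also assume that (a), (b) and (d) hold on every geometric fiber, because they hold generically and ampleness is an open condition.
The formation of the cokernel $N$ commutes with base change, so the chosen sections witness (c) on every fiber.

Now Proposition \ref{CharP} applies to a geometric fiber over a closed point of $\operatorname{Spec}R$.
The numbers $A^2$, $K_S\cdot A$, $K_S^2$ and $c_2(S)$ are constant in the family, so the inequality holds over $\mathbb C$.
\end{proof}

To deduce Theorem \ref{Appl}, we have to bound the signature from below.

\begin{dfn}
A surface $S$ over $X$ is \textit{$A$-minimal} if it has no $(-1)$-curve $E$ with $A\cdot E=0$.
Any such curve is contracted by $f$.
Blowing these curves down successively, we obtain an \textit{$A$-minimal model} of $S$, which is again a surface over $X$.
This process does not change $A^2$, $K_S\cdot A$, $g$ or $\chi(\OO_S)$.
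\end{dfn}

\begin{lem}\label{Adjoint}
Let $S$ be an $A$-minimal surface over $X$ that is not of general type, and put $m:=A^2$.
\begin{enumerate}
\item If $S$ is $\PP^2$ or a $\PP^1$-bundle over a curve, then $\delta m\le K_S\cdot A$.
\item Otherwise, $K_S+A$ is nef, and
$$\delta m\le3K_S\cdot A+m+8\chi(\OO_S)=3(2g-2)-2m+8\chi(\OO_S).$$
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) we have $\sigma(S)\ge0$, so Theorem \ref{Main} gives the claim.

In case (2), every $K_S$-negative extremal ray is spanned by a $(-1)$-curve $E$, and $(K_S+A)\cdot E\ge0$ by $A$-minimality.
Since $A$ is nef, the cone theorem shows that $K_S+A$ is nef.
Thus $(K_S+A)^2\ge0$.
By Noether's formula,
$$-\sigma(S)=8\chi(\OO_S)-K_S^2\le8\chi(\OO_S)+2K_S\cdot A+m,$$
and we apply Theorem \ref{Main} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Appl}(1)]
We assume $K_S\cdot A\le0$ and show that $\delta\le4$.
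Let $S'$ be a resolution of $f(S)$.
Some blow-up of $S$ maps onto $S'$, and the ramification formula gives $K_{S'}\cdot A\le0$.
So we may assume that $f$ is birational onto its image and that $S$ is $A$-minimal.
Then $g$ is the geometric genus of an integral curve of degree $m:=A^2$ in $\PP^n$.
In particular, $g=0$ if $m\le2$, and $g\le1$ if $m\le3$.

Suppose first that $\kappa(S)\ge0$.
Then $K_S$ is the sum of the pull-back of the nef canonical class of the minimal model and an effective divisor supported on the whole exceptional locus.
Both summands must have $A$-degree $0$.
By $A$-minimality $S$ is minimal, and the Hodge index theorem gives $K_S\equiv0$.
Hence $-\sigma(S)=8\chi(\OO_S)\le16$.
Moreover $m=2g-2>0$, which forces $m\ge4$.
Theorem \ref{Main} now yields $\delta\le4$.

Suppose next that $\kappa(S)=-\infty$, so that $\chi(\OO_S)\le1$.
In case (1) of Lemma \ref{Adjoint}, we get $\delta\le0$.
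In case (2), we get $\delta\le1+\frac8m<4$ if $m\ge3$, and $\delta m\le2-2m\le0$ if $m\le2$.
\end{proof}

\begin{proof}[Proof of (2)]
We may assume that $S$ is $A$-minimal.
If $S$ were $\PP^2$ or a Hirzebruch surface, then $-K_S$ would be big, so $K_S\cdot A<0$.
This contradicts Lemma \ref{Adjoint}(1) because $\delta\ge0$.
Hence Lemma \ref{Adjoint}(2) applies with $\chi(\OO_S)=1$, and it reads $(\delta+2)A^2\le6g+2$.
\end{proof}

\begin{proof}[Proof of (3)]
Let $\ell$ be a fiber, and let $\omega\equiv K_S-(2\gamma-2)\ell$ be the relative canonical class.
These two classes span the N\'eron--Severi space, with $\omega^2=\ell^2=0$ and $\omega\cdot\ell=-2$.
Hence
$$A\equiv-\frac e2\,\omega+\frac{A^2}{2e}\,\ell\quad\text{and}\quad K_S\cdot A=e(2\gamma-2)-\frac{A^2}e .$$
Since $\sigma(S)=0$, the claim is exactly Theorem \ref{Main}.
\end{proof}

\begin{proof}[Proof of (4)]
Let $\tilde B$ be the normalization of $B$, and let $S\to\tilde B$ be a resolution of the total space of the family.
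Its general fiber $\ell$ is $\PP^1$, with $A\cdot\ell=e$, so $\chi(\OO_S)=1-\gamma$.
The surface $S$ is a surface over $X$, and $S\to\tilde B\times X$ is birational onto its image.
The number $m:=A^2$ counts the members that meet a general linear space of codimension two, so $m=\deg B$.

Let $D\subset S$ be the preimage of a general hyperplane.
It is a smooth irreducible curve of genus $g$, and it has degree $e$ over $\tilde B$.
A general linear projection gives a map $D\to\PP^1$ of degree $m$ that separates the $e$ points of a general fiber of $D\to\tilde B$.
So $D\to\tilde B\times\PP^1$ is birational onto its image.
The Castelnuovo--Severi inequality gives $g\le e\gamma+(e-1)(m-1)$, that is,
\begin{equation}\label{CS}
2g-2\le e(2\gamma-2)+2(e-1)m .
\end{equation}

We apply Lemma \ref{Adjoint} to an $A$-minimal model of $S$.
In case (1), we have $\delta m\le2g-2-m$, and \eqref{CS} gives
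$$e(2\gamma-2)\ge(\delta+3-2e)m\ge(\delta+7-6e)m .$$
In case (2), $K_S+A$ is the sum of a nef divisor and an effective divisor, so $e-2=(K_S+A)\cdot\ell\ge0$.
Here \eqref{CS} gives
$$(3e-4)(2\gamma-2)\ge(\delta+8-6e)m\ge(\delta+7-6e)m .$$
In both cases, the right-hand side is positive and the coefficient of $2\gamma-2$ lies between $1$ and $3e$.
We conclude that $3e(2\gamma-2)\ge(\delta+7-6e)m$.
\end{proof}

\begin{rmk}
Let $\alpha\ge0$.
By Theorem \ref{Appl}(2), no rational surface over $X$ satisfies $K_S\cdot A\le\alpha A^2$ once $\delta>3\alpha+9$.
For hypersurfaces and fixed $\alpha$, this holds for all $d\ge\sqrt{6n}+O(1)$, in place of the linear bound of \cite{BR}.
\end{rmk}

\end{document}
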